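\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}

\title{Exact mixing thresholds for Ising models on planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ising model, Glauber dynamics, planar graphs, Kac--Ward matrix}
\subjclass[2020]{82C20, 82B20, 60J27, 05C10}

\begin{document}

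\begin{abstract}
We prove that the Glauber dynamics of the ferromagnetic Ising model mixes in polynomial time on every planar graph of maximal degree $\Delta$, in an arbitrary external field, as long as $\tanh\beta\le\tan\frac{\pi}{2\Delta}$.
For $\Delta=3,4,6$ this is the exact threshold.
The result follows from a local criterion that also covers the critical Ising models on isoradial graphs and circle patterns.
\end{abstract}

\maketitle

\section{Introduction}
Down to which temperature does the Glauber dynamics of the Ising model mix quickly on all graphs in a given class?
For graphs of maximal degree $\Delta$ the answer is dictated by the regular tree.
Mossel and Sly~\cite{MS} proved rapid mixing when $(\Delta-1)\tanh\beta<1$.
Mixing remains polynomial in the case of equality~\cite{CCYZ,PS}, and beyond this point it is exponentially slow on random regular graphs~\cite{GM}.

For planar graphs the tree cannot be the obstruction, since on finite trees of bounded degree mixing is polynomial at every temperature~\cite{BKMP}.
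The planar problem was studied by Hayes~\cite{Hayes} and Efthymiou~\cite{Efth} through the spectral radius of the adjacency matrix.
This gives mixing times of optimal order for $\tanh\beta$ below roughly $(8\Delta)^{-1/2}$ when $\Delta$ is large, but for $\Delta\le10$ it does not reach the threshold of the tree.
For boxes of the square lattice the picture is complete: mixing is slow below the critical temperature~\cite{CCS}, and Lubetzky and Sly~\cite{LS} proved that it is polynomial at criticality.
To our knowledge, the threshold for the class of all planar graphs of maximal degree $\Delta$ has not been known for any $\Delta\ge3$.

A candidate comes from the equilibrium theory.
Lis~\cite{Lis14,Lis} showed that the Kac--Ward transition matrix is a contraction whenever certain angles, which encode the coupling constants, add up to at most $\pi$ around each vertex.
Strict contraction gives exponential decay of correlations.
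For circle patterns the angles add up to exactly $\pi$, and a null vector of the Kac--Ward matrix shows that the model is critical~\cite{Lis}.
For constant couplings the angle condition holds if $\tanh\beta\le\tan\frac\pi{2\Delta}$, a bound that was recently obtained for periodic lattices also in~\cite{JB}.
It does not imply uniqueness of the Gibbs measure, as trees show.

In this article we prove that the angle condition implies polynomial mixing, in every external field and including the case of equality.
This settles the planar problem for $\Delta=3,4,6$.
The thresholds for $\tanh\beta$ are $1/\sqrt3$, $\sqrt2-1$ and $2-\sqrt3$, compared with $1/2$, $1/3$ and $1/5$ for general graphs.
In other words, the honeycomb, square and triangular lattices are the first planar graphs of their degree to become slow.

As in~\cite{Lis}, we combine the contraction at each vertex with a null vector of the Kac--Ward matrix.
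Ours is a fermionic observable, and the new step is to divide it by the square root of the primitive of its square before applying the contraction.
This produces a discrete version of Moser's logarithmic estimate~\cite{Moser}, from which we bound the effective coupling across an annulus by the inverse of its extremal length.
Related crossing estimates are known for lattices and for s-embeddings with regularity assumptions~\cite{CS,CDH,Mahfouf,CW}.
Those are two-sided and rely on the geometry of the embedding, while ours is one-sided and holds on any planar graph.
The circle packing theorem then supplies annuli on all scales, an inequality of Ding, Song and Sun~\cite{DSS} removes the external field, and we conclude by a recursion over two overlapping blocks as in~\cite{LS}.

We do not identify the optimal exponent of the polynomial.
For degrees other than $3,4,6$ we enlarge the known range of polynomial mixing, but locate the threshold only up to a constant factor.

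The results are stated in Sect.~\ref{sec:main}.
The observable is studied in Sect.~\ref{sec:KW} and is used in Sect.~\ref{sec:coupling} to bound the effective coupling.
Sect.~\ref{sec:proofs} contains the proofs of the results on mixing, and Sect.~\ref{sec:other} gives two further applications.
A lemma about covering graphs is deferred to the appendix.

\section{Main results}\label{sec:main}
Let $G=(V,E)$ be a finite graph with $n\ge2$ vertices, simple unless stated otherwise.
The \emph{Ising model} with coupling constants $J\in(0,\infty)^E$ and external field $h\in\mathbb R^V$ is the probability measure
\[
\mu(\sigma)\propto\exp\Big(\sum_{e=\{u,v\}\in E}J_e\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big),\qquad\sigma\in\{-1,1\}^V.
\]
Boundary conditions are a special case of external fields.
We write $\langle\cdot\rangle$ for the expectation when $h=0$, and we put $L=\max_v\sum_{e\ni v}J_e$.
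The model \emph{at inverse temperature $\beta$} is the one with $J\equiv\beta$.

In the \emph{Glauber dynamics} every spin is resampled at rate one from its conditional law given the other spins.
The \emph{mixing time} $\tmix$ is the first time at which the total variation distance to $\mu$ is at most $1/4$ for all initial states.
The \emph{relaxation time} is
\[
\trel=\sup_\varphi\frac{\Var\varphi}{\sum_{v\in V}\cV_{V\setminus\{v\}}(\varphi)},\qquad\text{where}\quad\cV_A(\varphi)=\mu\big[\Var(\varphi\mid\sigma_A)\big]
\]
and $\varphi$ ranges over non-constant functions.
Recall that $\tmix\ge\trel\log2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every $\Delta\ge3$,
\begin{itemize}
\item[(i)] if $\tanh\beta\le\tan\frac\pi{2\Delta}$, then $\tmix\le n^C$ for all planar graphs of maximal degree at most $\Delta$ and all external fields,
\item[(ii)] if $\Delta\in\{3,4,6\}$ and $\tanh\beta>\tan\frac\pi{2\Delta}$, then there are $c>0$ and arbitrarily large planar graphs of maximal degree $\Delta$ for which $\tmix\ge e^{c\sqrt n}$ at $h=0$.
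\end{itemize}
\end{theorem}

Both parts come from more general statements.
We say that $(G,J)$ satisfies the \emph{angle condition with margin} $\varepsilon>0$ if there are angles $\theta_{v,e}\in(0,\frac\pi2-\varepsilon]$, one for each edge $e$ and each endpoint $v$ of $e$, such that
\begin{align}
\sum_{e\ni v}\theta_{v,e}&\le\pi&&\text{for all }v\in V,\label{eq:sum}\\
\tanh^2J_e&\le\tan\tfrac{\theta_{u,e}}2\tan\tfrac{\theta_{v,e}}2&&\text{for all }e=\{u,v\}\in E.\label{eq:cc}
\end{align}
The angles need not come from an embedding, and the condition passes to subgraphs.

\begin{theorem}\label{thm:fast}
If $G$ is planar and $(G,J)$ satisfies the angle condition with margin $\varepsilon$, then for every external field,
\[
\tmix\le n^{C(1+L)},
\]
where $C$ depends only on $\varepsilon$.
\end{theorem}

An infinite graph $\mathbb G$ is \emph{isoradial} if there is a tiling of the plane by rhombi of unit side in which the diagonals of each rhombus are an edge of $\mathbb G$ and its dual edge.
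Let $\theta_e$ be half of the angle of the rhombus at an endpoint of $e$.
Baxter's critical couplings~\cite{Baxter} are given by $\tanh J^c_e=\tan\frac{\theta_e}2$.
The next statement is classical for the square lattice~\cite{CCS}.

\begin{theorem}\label{thm:slow}
Let $\mathbb G$ be isoradial with $\varepsilon\le\theta_e\le\frac\pi2-\varepsilon$ for all $e$, and let $\beta>1$.
There is $c>0$ such that for all large $R$, the model with couplings $\beta J^c$ and $h=0$ on the subgraph induced by the vertices in $[-5R,5R]^2$ has $\trel\ge e^{cR}$.
\end{theorem}

Theorem~\ref{thm:fast} rests on an equilibrium estimate, in which we allow multiple edges.
For vertices $a\ne b$, define the \emph{effective coupling} $J(a,b)$ by
\[
\tanh J(a,b)=\langle\sigma_a\sigma_b\rangle .
\]
The angle condition holds \emph{away from $a$ and $b$} if angles are given at all other vertices, \eqref{eq:sum} holds at these vertices, and \eqref{eq:cc} holds for the edges between them.
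A \emph{separating metric} is a function $\rho:V\to[0,\frac14]$ with $\rho_a=\rho_b=0$ whose sum along every path from $a$ to $b$ is at least $1$.
We write $\|\rho\|^2=\sum_v\rho_v^2$.
Apart from the cap at $\frac14$, the infimum of $\|\rho\|^2$ is the inverse of the vertex extremal length of~\cite{HeS}.

\begin{theorem}\label{thm:coupling}
If $G$ is planar and the angle condition with margin $\varepsilon$ holds away from $a$ and $b$, then for every separating metric $\rho$,
\[
J(a,b)\le C\|\rho\|^2,
\]
where $C$ depends only on $\varepsilon$.
\end{theorem}

Here are three settings to which Theorem~\ref{thm:fast} applies.

\begin{example}
The critical models on duals of circle patterns in~\cite{Lis} are defined by equality in \eqref{eq:sum} and \eqref{eq:cc}.
If the angles lie in $[\varepsilon,\frac\pi2-\varepsilon]$, then $L$ is bounded.
Hence all their finite subgraphs mix in polynomial time at and above the critical temperature.
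This includes isoradial graphs, where Theorem~\ref{thm:slow} gives the converse.
On $\mathbb Z^2$ it extends the polynomial bound of~\cite{LS} to arbitrary domains, diluted couplings and arbitrary external fields.
\end{example}

\begin{example}\label{ex:large}
Every planar graph has an orientation with out-degrees at most $3$.
If the maximal degree is $\Delta\geq3$, give each edge the angle $\frac\pi6$ at its tail and $\frac\pi{2\Delta}$ at its head.
Since $\tan\frac\pi{12}\tan\frac\pi{4\Delta}>\frac1{5\Delta}$, mixing is polynomial when $\Delta\tanh^2\beta\le\frac15$, with an exponent depending on $\Delta$.
Together with Theorem~\ref{thm:main}, this exceeds the range of~\cite[Corollary~2.4]{Efth} for every $\Delta\ge3$.
The order $\Delta^{-1/2}$ is correct by Remark~\ref{rem:large}.
\end{example}

\begin{example}
The choice $\theta_{v,e}=2\arctan\tanh J_e\le2J_e$ shows that every planar ferromagnet with $L\le\frac\pi2$ has $\tmix\le n^C$ for an absolute constant $C$.
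Without planarity this fails for every $L>1$, as the Curie--Weiss model shows.
\end{example}

\section{The Kac--Ward inequality and the fermionic observable}\label{sec:KW}
We first write the contraction property of the Kac--Ward matrix as an inequality for a quadratic form (Lemma~\ref{lem:KW}).
We then introduce an observable whose square has a positive primitive (Lemma~\ref{lem:U}).
The new ingredient is Proposition~\ref{prop:flow}, which builds from these a flow whose divergence controls the logarithm of the primitive.

For $\theta\in(0,\frac\pi2)$ and $t=\tan\frac\theta2$, let
\begin{equation}\label{eq:Q}
Q_\theta(y,z)=\frac{(y-z)^2}{2t}-\frac{t(y+z)^2}2=\frac{(y^2+z^2)\cos\theta-2yz}{\sin\theta}.
\end{equation}

\begin{lemma}\label{lem:KW}
Let $\theta_1,\dots,\theta_d\in(0,\frac\pi2)$ have sum at most $\pi$, and let $F_0,\dots,F_d\in\mathbb R$ satisfy $F_d=-F_0$. Then
\[
\sum_{i=1}^dQ_{\theta_i}(F_{i-1},F_i)\ge0.
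\]
\end{lemma}

With $t_i=\tan\frac{\theta_i}2$, this says that the matrix $\big(\sgn(l-i)\sqrt{t_it_l}\big)_{i,l}$ has norm at most one.
Up to phases, that matrix is the block of the Kac--Ward transition matrix at a vertex.
The lemma is therefore the norm bound of~\cite[Lemma~2.4]{Lis14} and~\cite[Lemma~3.3]{Lis}.
We give a direct proof.

\begin{proof}
Let $s_i=\theta_1+\dots+\theta_i$, and let $y$ be the continuous function on $[0,s_d]$ with $y(s_i)=F_i$ that solves $y''=-y$ between these points.
Integration by parts gives $\int_{s_{i-1}}^{s_i}(y'^2-y^2)=Q_{\theta_i}(F_{i-1},F_i)$.
The antiperiodic extension of $y$ has mean zero and period $2s_d\le2\pi$, so $\int y'^2\ge\int y^2$ by Wirtinger's inequality.
\end{proof}

For the rest of this section $G$ is a connected plane graph without loops, $h=0$, and the vertices $a\ne b$ lie on a common face.
Draw through this face an auxiliary edge $e_0\notin E$ from $a$ to $b$.
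By \emph{faces} we now mean the faces of $G+e_0$.
Let $o\ne o'$ be the two faces adjacent to $e_0$.

A \emph{disorder line} to a face $f$ is a set $\gamma\subset E$ whose dual edges have boundary $o+f$ modulo two.
Every face has one, because $e_0$ is not a loop and so the dual graph stays connected without the dual of $e_0$.
With $x=\langle\sigma_a\sigma_b\rangle$, define for $v\in V$
\[
\Phi(v,\gamma)=\Big\langle\sigma_v\,(\sigma_b-x\sigma_a)\prod_{e=\{u,w\}\in\gamma}e^{-2J_e\sigma_u\sigma_w}\Big\rangle .
\]
This is a combination of two order-disorder correlators of Kadanoff and Ceva~\cite{KC}, closely related to the crossing observable of~\cite[Sect.~6]{CS}.
It corresponds to a null vector of the Kac--Ward matrix away from $e_0$, and we derive the three properties that we need.

First, two disorder lines to the same face differ by an edge cut of $G+e_0$ that avoids $e_0$, that is, by the edge boundary of a set $S\subset V\setminus\{a,b\}$.
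Flipping the spins in $S$ shows that passing from one line to the other multiplies $\Phi(v,\cdot)$ by $-1$ if $v\in S$, and by $1$ otherwise.
In particular, the square $\Phi^2(v,f):=\Phi(v,\gamma)^2$ depends only on $v$ and the face $f$.
For $v\notin\{a,b\}$, let $e_1,\dots,e_d$ be the edges at $v$ in cyclic order, with $e_i$ lying between the faces $f_{i-1}$ and $f_i$, where $f_d=f_0$.
If $\gamma$ is a disorder line to $f_0$, then taking $S=\{v\}$ we find that the numbers
\begin{equation}\label{eq:anti}
F_i=\Phi\big(v,\gamma\triangle\{e_1,\dots,e_i\}\big)\qquad\text{satisfy}\qquad F_d=-F_0 .
\end{equation}

Second, let $e=\{u,v\}\in E$ lie between the faces $f$ and $g$, and let $\gamma$ be a disorder line to $f$.
Put $y_w=\Phi(w,\gamma)$ and $z_w=\Phi(w,\gamma\triangle\{e\})$.
Since $e^{\mp2J_e\sigma_u\sigma_v}=\cosh2J_e\mp\sigma_u\sigma_v\sinh2J_e$, we have
\begin{equation}\label{eq:prop}
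z_v=y_v\cosh2J_e\mp y_u\sinh2J_e,\qquad z_u=y_u\cosh2J_e\mp y_v\sinh2J_e,
\end{equation}
with the same sign in both equations. It follows that
\begin{equation}\label{eq:cons}
z_v^2-z_u^2=y_v^2-y_u^2,\qquad(y_v-z_v)^2=(y_u+z_u)^2\tanh^2J_e .
\end{equation}

Third, the empty set is a disorder line to $o$.
The set of edges of $E$ at $a$ is a disorder line to $o'$, and it can be removed by flipping $\sigma_a$. Hence
\begin{equation}\label{eq:bv}
\begin{aligned}
\Phi^2(a,o)&=0,&\Phi^2(b,o)&=(1-x^2)^2,\\
\Phi^2(a,o')&=4x^2,\qquad&\Phi^2(b,o')&=(1+x^2)^2 .
\end{aligned}
\end{equation}

The function in the next lemma is, up to sign, the primitive introduced by Smirnov~\cite{Smirnov}.
Its positivity is a case of the maximum principle found in~\cite{Chelkak}.

\begin{lemma}\label{lem:U}
There is a strictly positive function $U$ on the vertices and faces such that $U(f)-U(v)=\Phi^2(v,f)$ whenever $v$ is incident to $f$, and
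\[
U(o')\ge\tfrac18e^{4J(a,b)}\,U(o).
\]
\end{lemma}
\begin{proof}
The incidences between vertices and faces form a quadrangulation of the sphere, with one quadrilateral for each edge of $G+e_0$.
The prescribed increments add up to zero around each quadrilateral, by \eqref{eq:cons} for the edges in $E$ and by \eqref{eq:bv} for $e_0$.
So $U$ exists, and we normalize it by $U(b)=(1-x^2)^2>0$.
Then $U(a)=U(o)=2(1-x^2)^2$ and $U(o')\ge(1+x^2)^2$.
The stated inequality follows from $(1+x^2)/(1-x^2)=\cosh2J(a,b)$.

For positivity it suffices to show that the minimum of $U$ over $V$ is attained at $a$ or $b$.
Suppose that it is attained at $v\notin\{a,b\}$.
For any edge $e=\{u,v\}$ we have $y_v^2-y_u^2=U(u)-U(v)\ge0$, so \eqref{eq:prop} gives $y_vz_v\ge e^{-2J_e}y_v^2$.
Exchanging the two faces, we also get $y_vz_v\ge e^{-2J_e}z_v^2$.
Thus two consecutive numbers in \eqref{eq:anti} either both vanish, or are nonzero and have the same sign.
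As $F_d=-F_0$, they all vanish.
Then $U(u)-U(v)=-y_u^2\le0$, so the minimum is attained at every neighbor of $v$.
By connectivity it is attained at $a$ or $b$.
\end{proof}

Assume now that the angle condition with margin $\varepsilon$ holds away from $a$ and $b$.
Decreasing the angles, we may assume equality in \eqref{eq:cc}.
For $v\notin\{a,b\}$ and an edge $e\ni v$ between the faces $f$ and $g$, define
\[
j_{v,e}=\frac{Q_{\theta_{v,e}}(y_v,z_v)}{\sqrt{U(f)U(g)}},\qquad\ell_e=\Big|\log\frac{U(f)}{U(g)}\Big| .
\]
Since $Q_\theta$ is even and symmetric, $j_{v,e}$ depends neither on the disorder line nor on the order of $f$ and $g$. Let
\[
D_v=\sum_{e\ni v}j_{v,e},\qquad N_v=\sum_{e\ni v}\max(-j_{v,e},0),\qquad\Lambda_v=\sum_{e\ni v}\ell_e .
\]

\begin{proposition}\label{prop:flow}
We have $j_{u,e}=-j_{v,e}$ for every edge $e=\{u,v\}$ with $u,v\notin\{a,b\}$.
Moreover, there is $K=K(\varepsilon)$ such that for all $v\notin\{a,b\}$,
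\[
D_v\ge0,\qquad N_v\le4,\qquad\Lambda_v+N_v\le K\sqrt{D_v}.
\]
\end{proposition}
\begin{proof}
Write $t_w=\tan\frac{\theta_{w,e}}2$, so that $\tanh^2J_e=t_ut_v$.
By \eqref{eq:Q} and \eqref{eq:cons},
\[
2Q_{\theta_{v,e}}(y_v,z_v)=t_u(y_u+z_u)^2-t_v(y_v+z_v)^2 ,
\]
which is antisymmetric in $u$ and $v$.

Now fix $v$ and use the notation of \eqref{eq:anti}.
Put $\theta_i=\theta_{v,e_i}$, $t_i=\tan\frac{\theta_i}2$, $U_i=U(f_i)$, and
\[
\tilde F_i=F_i/\sqrt{U_i},\qquad q_i=Q_{\theta_i}(\tilde F_{i-1},\tilde F_i),\qquad W=\sum_iq_i .
\]
We still have $\tilde F_d=-\tilde F_0$, so $W\ge0$ by Lemma~\ref{lem:KW}.
Use the second form of \eqref{eq:Q} and $F_i^2=U_i-U(v)$.
The mixed terms in $j_{v,e_i}$ and $q_i$ agree, and
\begin{equation}\label{eq:key}
j_{v,e_i}-q_i=\cot\theta_i\Big[2\cosh\tfrac{\ell_{e_i}}2-2+U(v)\big(U_{i-1}^{-1/2}-U_i^{-1/2}\big)^2\Big]\ge\tfrac14\ell_{e_i}^2\cot\theta_i .
\end{equation}
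Therefore $D_v\ge W+\frac14\sum_i\ell_{e_i}^2\cot\theta_i\ge0$.
Since $\tan\theta_i\le\theta_i/\sin\varepsilon$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:Lambda}
\Lambda_v^2\le\frac{4\pi}{\sin\varepsilon}D_v .
\end{equation}

Let $M$ and $m$ be the maximum and the minimum of the numbers $\tilde F_i^2=1-U(v)/U_i\in[0,1]$.
By the first form of \eqref{eq:Q}, $q_i\ge-2t_iM$.
Together with \eqref{eq:key} and $t_i\le2\theta_i/\pi$, this gives $N_v\le4M\le4$.

It remains to bound $M$ by a multiple of $\sqrt{D_v}$.
We have $|\tilde F_i^2-\tilde F_{i-1}^2|\le1-e^{-\ell_{e_i}}\le\ell_{e_i}$, and hence $M-m\le\Lambda_v$.
By antiperiodicity there is an index $l$ with $\tilde F_{l-1}\tilde F_l\le0$, and for this index the second form of \eqref{eq:Q} gives $q_l\ge2m/t_l$.
The function $s\mapsto\tan s/s$ is strictly increasing and equals $4/\pi$ at $\pi/4$.
As $\theta_i/2\le\pi/4-\varepsilon/2$ for all $i$, while $(\pi-\theta_l)/2\ge\pi/4$, there is $\eta=\eta(\varepsilon)>0$ with
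\[
\sum_{i\ne l}t_i\le(1-\eta)\frac4\pi\cdot\frac{\pi-\theta_l}2\le(1-\eta)\tan\frac{\pi-\theta_l}2=\frac{1-\eta}{t_l}.
\]
Consequently $W\ge\frac2{t_l}\big(m-(1-\eta)M\big)\ge\frac2{t_l}(\eta M-\Lambda_v)$.
Since $t_l\le1$ and $0\le W\le D_v$, we obtain $\eta M\le\frac12D_v+\Lambda_v$.
By \eqref{eq:Lambda} this is the required bound when $D_v\le1$.
When $D_v>1$ we use $M\le1$.
\end{proof}

\section{The effective coupling}\label{sec:coupling}
In this section we prove Theorem~\ref{thm:coupling}.
We first treat the case where $a$ and $b$ lie on one face, and then reduce to it by unrolling the annulus between them.

\begin{proposition}\label{prop:quad}
In the setting of Theorem~\ref{thm:coupling}, assume that $a$ and $b$ lie on a common face.
Then $J(a,b)\le C\|\rho\|^2+1$, where $C$ depends only on $\varepsilon$.
\end{proposition}
\begin{proof}
We may discard loops and the components not containing $a$.
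If $b$ is discarded then $J(a,b)=0$, so we may assume that we are in the setting of Sect.~\ref{sec:KW}.
All sums over vertices below exclude $a$ and $b$.

Let $\xi_v$ be the least sum of $\rho$ along a path from $a$ to $v$, endpoints included, and let $I_v=[\xi_v-\rho_v,\xi_v]$.
For an edge $e=\{u,v\}$, the number $\xi_e=\min(\xi_u,\xi_v)$ belongs to both $I_u$ and $I_v$.
With $\chi(s)=\max(\min(s,1-s),0)$, define
\[
\phi_e=\chi(\xi_e),\qquad\phi_v=\min_{s\in I_v}\chi(s).
\]
Then $\phi_v\le\phi_e\le\phi_v+\rho_v$ for $e\ni v$.
Since $I_a=\{0\}$ and $I_b\subset[1,\infty)$, we have $\phi_e=0$ on all edges at $a$ or $b$.
By Proposition~\ref{prop:flow},
\begin{align*}
0=\sum_v\sum_{e\ni v}\phi_e^2\,j_{v,e}&\ge\sum_v\big(\phi_v^2D_v-(2\phi_v\rho_v+\rho_v^2)N_v\big)\\
&\ge\sum_v\big(\phi_v^2D_v-2K\rho_v\phi_v\sqrt{D_v}-4\rho_v^2\big).
\end{align*}
Using $2K\rho_v\phi_v\sqrt{D_v}\le\frac12\phi_v^2D_v+2K^2\rho_v^2$, we arrive at
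\begin{equation}\label{eq:cacc}
\sum_v\phi_v^2D_v\le(4K^2+8)\|\rho\|^2 .
\end{equation}

Fix $s\in[\frac38,\frac58]$.
The set $\{v\in V:\xi_v<s\}$ contains $a$ and not $b$, so its edge boundary in $G+e_0$ contains $e_0$.
The duals of the other edges of this boundary therefore contain a path from $o$ to $o'$.
Each of these edges has an endpoint $v$ with $\xi_v\ge s$, and this endpoint satisfies $s\in I_v$.
In particular $v\notin\{a,b\}$, and $\phi_v\ge\frac18$ because $\rho_v\le\frac14$. Thus
\[
\log\frac{U(o')}{U(o)}\le\sum_{v:\,s\in I_v}\Lambda_v\le8K\sum_{v:\,s\in I_v}\phi_v\sqrt{D_v}.
\]
We integrate over $s$ and apply the Cauchy--Schwarz inequality and \eqref{eq:cacc} to get
\[
\frac14\log\frac{U(o')}{U(o)}\le8K\sum_v\rho_v\phi_v\sqrt{D_v}\le8K\sqrt{4K^2+8}\,\|\rho\|^2 .
\]
By Lemma~\ref{lem:U}, the left-hand side is at least $J(a,b)-\frac14\log8$.
\end{proof}

Now let $G$ be any graph drawn on the Riemann sphere with $a=0$ and $b=\infty$.
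Let $G_k$ be its preimage under $z\mapsto z^k$, with the lifted couplings, and let $J_k(a,b)$ be the effective coupling in $G_k$.
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:cover}
For all $k\ge1$, we have $J_k(a,b)\ge kJ(a,b)$.
\end{lemma}

We also use a simple observation.
The number $e^{2J(a,b)}$ is the ratio of the partition functions restricted to $\sigma_a=\sigma_b$ and to $\sigma_a\ne\sigma_b$.
Hence
\begin{equation}\label{eq:delete}
\text{deleting an edge $e$ changes $J(a,b)$ by at most $J_e$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
The angles lift to $G_k$, and $\rho$ lifts to a separating metric of squared norm $k\|\rho\|^2$.
Fix a curve from $a$ to $b$ that avoids the other vertices and crosses the edges of $G$ finitely many times.
Delete from $G_k$ the edges crossed by one lift of this curve.
Their total coupling is at most a constant $\Sigma$ independent of $k$, and after the deletion $a$ and $b$ lie on a common face.
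By Lemma~\ref{lem:cover}, \eqref{eq:delete} and Proposition~\ref{prop:quad},
\[
kJ(a,b)\le J_k(a,b)\le Ck\|\rho\|^2+1+\Sigma .
\]
Divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}
We need two more lemmas.
One finds large sets of vertices separated by an annulus of bounded modulus, and the other turns a bound on their effective coupling into a bound on variances.
The first is a variant of the geometric proof of the planar separator theorem~\cite{MTTV}, in the form given by Har-Peled~\cite{HP}.

\begin{lemma}\label{lem:sep}
Let $G$ be a planar graph with $n\ge n_0:=20000$ vertices.
There are disjoint sets $A,B,X\subset V$ with $|A|,|B|\ge n/20$ and $|X|\le768$ that have the following property.
If we delete $X$, identify $A$ to a vertex $a$ and identify $B$ to a vertex $b$, then the resulting graph is planar and has a separating metric with $\|\rho\|^2\le48$.
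\end{lemma}
\begin{proof}
By the circle packing theorem~\cite{Koebe} there are closed discs $\mathsf D_v\subset\mathbb C$, $v\in V$, with disjoint interiors, such that adjacent vertices have tangent discs.
Normalize them so that $\{|z|\le1\}$ is a smallest closed disc containing at least $n/10$ of the centers.
The square $[-2,2]^2$ is covered by nine discs of radius less than one, so at least $n/10$ centers lie in $\{|z|\ge2\}$.

Let $r_v$ be the length of the interval $\{|z|:z\in\mathsf D_v\}\cap[1,2]$.
Then $\mathsf D_v$ contains a disc of diameter $r_v$ lying in $\{1\le|z|\le2\}$, and comparing areas gives $\sum_vr_v^2\le12$.
Hence $X=\{v:r_v>\frac18\}$ has at most $768$ elements.
Let $A$ and $B$ consist of the vertices outside $X$ whose discs meet $\{|z|\le1\}$ and $\{|z|\ge2\}$ respectively.
Both have at least $n/10-768\ge n/20$ elements.
The discs of $A$ lie in $\{|z|\le\frac98\}$, and those of $B$ lie in $\{|z|\ge\frac{15}8\}$.
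So $A$ and $B$ are disjoint, and the sum of $r_v$ over the inner vertices of any path between them is at least $\frac34$.
We can therefore take $\rho_v=2r_v$ for $v\notin A\cup B\cup X$.

To see planarity, place each $v\notin X$ at a point of $\mathsf D_v$, chosen in $\{|z|\le1\}$ if $v\in A$, in $\{|z|\ge2\}$ if $v\in B$, and at the center otherwise.
Draw each edge that does not lie within $A$ or within $B$ as two segments meeting at the point of tangency.
Stop it when it first reaches $\{|z|\le1\}$ or $\{|z|\ge2\}$, and shrink these two discs of the sphere to points.
\end{proof}

For disjoint nonempty $A,B\subset V$, let $J(A,B)$ be the effective coupling in the graph in which $A$ and $B$ are identified to vertices $a$ and $b$.
It is defined at zero field.
The field will be handled by the inequality of Ding, Song and Sun~\cite[Corollary~1.3]{DSS}: on every finite graph with nonnegative couplings, and for every $h$,
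\begin{equation}\label{eq:DSS}
\operatorname{Cov}_\mu(\sigma_u,\sigma_v)\le\langle\sigma_u\sigma_v\rangle .
\end{equation}

We also use the perturbation argument of Holley and Stroock~\cite{HoS}.
The quantity $\cV_A(\varphi)$ is the minimum of $\mu[(\varphi-\psi)^2]$ over functions $\psi$ of $\sigma_A$, and $\Var=\cV_\emptyset$.
Therefore an inequality $\Var\le\sum_i\cV_{A_i}$ for a measure $\nu$ implies the same inequality for $\mu$, with the right-hand side multiplied by $\max\frac\mu\nu/\min\frac\mu\nu$.

\begin{lemma}\label{lem:blocks}
For every external field and every function $\varphi$,
\[
\Var\varphi\le e^{4J(A,B)}\big(\cV_A(\varphi)+\cV_B(\varphi)\big).
\]
\end{lemma}
\begin{proof}
Let $p$ be the law of $(\sigma_A,\sigma_B)$, write $+$ and $-$ for the constant configurations, and set
\[
r(\alpha,\alpha')=\log\frac{p(\alpha,\alpha')\,p(-,-)}{p(\alpha,-)\,p(-,\alpha')} .
\]
The measure $\mu$ is log-supermodular, and this property passes to marginals~\cite{KR}.
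Hence $r$ is nondecreasing in both variables, and $0\le r\le r(+,+)$.

In the graph with $A$ and $B$ identified, and with the induced field, the law of $(\sigma_a,\sigma_b)$ is an Ising model on one edge with coupling $\frac14r(+,+)$ and some field.
We can cancel this last field by changing $h_a$ and $h_b$, which does not affect the coupling.
The covariance of $\sigma_a$ and $\sigma_b$ then equals $\tanh\frac14r(+,+)$, and \eqref{eq:DSS} gives $r(+,+)\le4J(A,B)$.

Under the probability measure $\nu\propto e^{-r(\sigma_A,\sigma_B)}\mu$, the configurations $\sigma_A$ and $\sigma_B$ are independent.
By orthogonality, the variances of $\nu[\varphi\mid\sigma_A]$ and $\nu[\varphi\mid\sigma_B]$ add up to at most that of $\varphi$.
Equivalently, $\Var\le\cV_A+\cV_B$ holds for $\nu$.
The perturbation argument finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Fix $\varepsilon$ and $L$.
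Let $\tau(n)$ be the supremum of $\trel$ over all planar models with at most $n$ vertices, margin $\varepsilon$, $\max_v\sum_{e\ni v}J_e\le L$, and an arbitrary field.
Let $\nu$ be the product measure obtained by setting the couplings to zero.
It has relaxation time one, and $\max\frac\mu\nu/\min\frac\mu\nu\le e^{Ln}$.
Hence $\tau(n)\le e^{Ln}$.

Consider a model with $n\ge n_0$ vertices, and take $A,B,X$ from Lemma~\ref{lem:sep}.
The planar graph in that lemma satisfies the angle condition away from $a$ and $b$.
By Theorem~\ref{thm:coupling} and \eqref{eq:delete},
\[
J(A,B)\le\kappa:=48C+768L .
\]
Conditionally on $\sigma_A$, the remaining spins form an Ising model on $G\setminus A$ with a modified field, so
\[
\cV_A(\varphi)\le\tau(19n/20)\sum_{v\notin A}\cV_{V\setminus\{v\}}(\varphi).
\]
The same holds for $B$, and Lemma~\ref{lem:blocks} gives $\trel\le2e^{4\kappa}\tau(19n/20)$.
Iterating $O(\log n)$ times, we obtain $\tau(n)\le n^{C'(1+L)}$ for all $n\ge2$, with $C'=C'(\varepsilon)$.

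It remains to bound $\tmix$ uniformly in the field.
With probability at least $\frac78$, every spin has been updated by time $\log8n$.
An update of $v$ produces each value with probability at most $e^{2L}$ times its probability under $\nu$.
Considering the last update of each spin, we see that on this event the conditional law of the configuration is at most $e^{2Ln}\nu\le e^{3Ln}\mu$.
After a further time $t$, its total variation distance to $\mu$ is therefore at most $\frac12e^{3Ln/2-t/\trel}$. Thus
\[
\tmix\le\log8n+\trel\big(\tfrac32Ln+\log4\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
We use the following case of~\cite[Theorem~2.1(i)]{Lis}.
On an isoradial graph with angles in $[\varepsilon,\frac\pi2-\varepsilon]$ and couplings $\beta'J^c$ with $\beta'<1$, the two-point function with free boundary conditions decays exponentially in the distance, uniformly in the two points.
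We apply it to the dual graph $\mathbb G^*$, which is isoradial with angles $\frac\pi2-\theta_e$.

Couple the spins with a random-cluster configuration $\omega$ in the usual way (see~\cite{Grimmett}).
The dual configuration is a random-cluster model with couplings $J^*$ given by $\tanh J^*_e=e^{-2\beta J^c_e}$.
For $\beta=1$ these are the critical couplings of $\mathbb G^*$.
Since the angles lie in a compact interval, for $\beta>1$ they are at most $\beta'$ times the critical ones, for some $\beta'<1$.

Let $f\in[-4R,4R]^2$ be a dual vertex, and let $S$ be the set of dual vertices within distance $R/4$ of $f$.
By comparison of boundary conditions, the probability that a dual open path from $f$ leaves $S$ is at most the magnetization at $f$ in the dual model on $S$ with plus boundary conditions.
The magnetization is concave along rays of nonnegative fields~\cite{GHS}, so this is at most
\[
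\sum_{g\in S,\ g'\notin S,\ g\sim g'}J^*_{\{g,g'\}}\langle\sigma_f\sigma_g\rangle^{\mathrm{free}}_{S,J^*}\le e^{-cR}
\]
for large $R$.
A union bound and planar duality show that, with probability at least $1-e^{-c'R}$, each of the four rectangles
\[
[-3R,3R]\times\pm[R,2R],\qquad\pm[R,2R]\times[-3R,3R]
\]
is crossed lengthwise by an open path of $\omega$.
These paths then belong to one cluster.

Let $\mathcal S^\pm$ be the event that all four rectangles are crossed lengthwise by paths of spin $\pm1$, and let $\mathcal B$ be the complement of $\mathcal S^+\cup\mathcal S^-$.
We have shown that $\mu(\mathcal B)\le e^{-c'R}$.
A horizontal and a vertical crossing share a vertex near the common corner of their rectangles.
Hence a configuration in $\mathcal S^+$ and one in $\mathcal S^-$ differ in at least two spins.
So if a single flip changes $\varphi=\mathbf 1_{\mathcal S^+}$, then one of the two configurations is in $\mathcal B$, and this gives $\cV_{V\setminus\{v\}}(\varphi)\le\mu(\mathcal B)$ for all $v$.
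By symmetry $\Var\varphi\to\frac14$ as $R\to\infty$.
There are $O(R^2)$ vertices, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), take all angles equal to $\pi/\Delta$, so that the margin is at least $\pi/6$.
The function $\theta\mapsto\artanh\tan\frac\theta2$ is convex and vanishes at zero, so $L\le\Delta\beta\le3\artanh\tan\frac\pi6<2$.
Now apply Theorem~\ref{thm:fast}.
For (ii), apply Theorem~\ref{thm:slow} to the honeycomb, square and triangular lattices, which are isoradial with $\theta_e=\pi/\Delta$.
\end{proof}

\begin{remark}\label{rem:large}
Replace every edge of the square lattice by $\lfloor\Delta/4\rfloor$ paths of length two.
Summing out the new spins leaves a coupling of at least $\lfloor\Delta/4\rfloor\tanh^2\beta$, which is supercritical once it reaches $\frac12$.
The same test function $\varphi$ then gives $\tmix\ge e^{c\sqrt n}$.
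Together with Example~\ref{ex:large}, this places the planar threshold between two constant multiples of $\Delta^{-1/2}$.
\end{remark}

\section{Further applications}\label{sec:other}
\subsection*{Recurrent graphs}
Exponential decay of correlations gives uniqueness of the Gibbs measure when the contraction is strict and the graph grows subexponentially.
On recurrent graphs with one end, Theorem~\ref{thm:coupling} removes both restrictions.

\begin{corollary}
Let $\mathbb G$ be an infinite, connected planar graph of bounded degree that is recurrent and has one end.
If the angle condition holds with a positive margin, then the magnetization with plus boundary conditions and $h=0$ vanishes at every vertex.
\end{corollary}
\begin{proof}
Fix a vertex $a$.
Exhaust $\mathbb G$ by finite sets that contain $a$ and its neighbors and have connected complements.
Contracting the complement to a vertex $b$ leaves a planar graph, and the finite volume magnetization at $a$ is $\tanh J(a,b)$.
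By recurrence there are functions $g$ on these graphs with $g(a)=0$ and $g(b)=1$ whose Dirichlet energies tend to zero.
Put $\rho_v=\sum_{\{u,v\}\ni v}|g(u)-g(v)|$ for $v\notin\{a,b\}$, the sum being over the edges at $v$.
Then $\|\rho\|\to0$, and $\rho$ is eventually a separating metric.
Hence $J(a,b)\to0$.
\end{proof}

\subsection*{Approximate counting}
For general ferromagnets with fields of both signs, approximating the partition function is as hard as approximately counting independent sets in bipartite graphs~\cite{GJ}.
The class of models in Theorem~\ref{thm:fast} is closed under conditioning on a spin.
For fixed $\varepsilon$ and $L$, estimating the conditional marginals one at a time therefore gives a fully polynomial randomized approximation scheme for the partition function in this class, with arbitrary fields.
We do not know whether the theorem extends to couplings of both signs, where \eqref{eq:DSS} is no longer available.

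\appendix
\section{}\label{app}
We prove Lemma~\ref{lem:cover} by combining Kaufman's spinor representation of the transfer matrix~\cite{Kaufman} with total positivity.
A real matrix is \emph{totally nonnegative} if all its minors are nonnegative.
Such matrices are closed under products, and their eigenvalues are real and nonnegative~\cite{GK}.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
A \emph{grid} has the vertices $a$, $b$ and $(r,s)$, where $1\le r\le m-1$ and $s\in\mathbb Z/N\mathbb Z$.
Its horizontal edges join $(r,s)$ to $(r,s+1)$.
Its vertical edges join $(r-1,s)$ to $(r,s)$ for $1\le r\le m$, with the convention $(0,s)=a$ and $(m,s)=b$.
On a sufficiently fine grid we can approximate the drawing of $G$, representing the vertices by small disjoint trees and the edges by disjoint paths between these trees.
Give one edge on each path the corresponding coupling $J_e$.
Give the other edges of the paths and trees the coupling $\infty$, and give all remaining edges the coupling $0$.
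The model on the grid then reduces to the model on $G$, and the same is true for the $k$-fold covers.
By continuity of correlations in the couplings, it suffices to prove the lemma for a grid with couplings in $(0,\infty)$.

Fix $\sigma_a=1$, and encode a column by the $m$ products $\sigma_{(r-1,s)}\sigma_{(r,s)}$.
Let $X_r,Y_r,Z_r$ be the Pauli matrices on the $r$-th factor of $(\mathbb C^2)^{\otimes m}$, and put $O_{2r-1}=Z_r$ and $O_{2r}=X_rX_{r+1}$.
A vertical edge of coupling $J$ acts as $e^{JZ_r}$.
A horizontal one acts as $e^J+e^{-J}X_rX_{r+1}$, which is a positive multiple of $e^{J^*X_rX_{r+1}}$ with $\tanh J^*=e^{-2J}$.
Up to a constant, the transfer matrix $T$ for one turn around the grid is thus a product of factors $e^{cO_l}$ with $c>0$ and $1\le l\le2m-1$.
With $P=Z_1\cdots Z_m$, which commutes with $T$ and represents $\sigma_a\sigma_b$,
\[
\tanh J_k(a,b)=\frac{\tr PT^k}{\tr T^k}.
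\]

The matrices
\[
\psi_{2r-1}=i^{2r-1}Z_1\cdots Z_{r-1}X_r,\qquad\psi_{2r}=i^{2r}Z_1\cdots Z_{r-1}Y_r
\]
anticommute with each other and with $P$, and $\psi_l^2=(-1)^l$.
The matrix $O_l$ anticommutes with $\psi_l$ and $\psi_{l+1}$, commutes with the others, and satisfies $O_l\psi_l=\psi_{l+1}$ and $O_l\psi_{l+1}=\psi_l$.
Conjugation by $e^{cO_l}$ therefore preserves the span of $\psi_1,\dots,\psi_{2m}$.
It acts there by
\[
\begin{pmatrix}\cosh2c&\sinh2c\\ \sinh2c&\cosh2c\end{pmatrix}
\]
in the coordinates $l,l+1$, and by the identity in the other coordinates.
Hence conjugation by $T$ acts on this span by an invertible, totally nonnegative matrix $M$ that preserves the quadratic form $\sum_l(-1)^ly_l^2$.
The spectrum of $M$ is thus positive and invariant under inversion.

The ordered products of distinct $\psi_l$ form a basis of the full matrix algebra.
Modulo shorter products, conjugation by $T^k$ acts on the products of length $p$ as the $p$-th exterior power of $M^k$.
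Taking the trace of this conjugation, and of the one by $PT^k$, we get
\[
\tr T^k\,\tr T^{-k}=\det(I+M^k),\qquad\tr PT^k\,\tr PT^{-k}=\det(I-M^k).
\]
Conjugation by $\prod_rX_r\prod_{r\text{ even}}Z_r$ negates every $O_l$.
Since the $O_l$ are symmetric, it maps the transpose of $T$ to $T^{-1}$, and it maps $P$ to $\pm P$.
It follows that $\tr T^{-k}=\tr T^k$ and $\tr PT^{-k}=\pm\tr PT^k$, and so
\[
\tanh^2J_k(a,b)=\frac{|\det(I-M^k)|}{\det(I+M^k)} .
\]
The left-hand side is positive, so the eigenvalues of $M$ are $w_1^{\pm1},\dots,w_m^{\pm1}$ with $w_r\in(0,1)$.
Therefore $\tanh J_k(a,b)=\prod_r(1-w_r^k)/(1+w_r^k)$, which can be written as
\[
\artanh e^{-2J_k(a,b)}=\sum_r\artanh w_r^k=\sum_rg(\artanh w_r),\qquad g(s)=\artanh(\tanh^ks).
\]
With $w=\tanh s$, we have $g'(s)=k\big/\sum_{l=0}^{k-1}\cosh\big((2l-k+1)\log w\big)$, which is nondecreasing in $s>0$.
So $g$ is convex with $g(0)=0$, and hence superadditive.
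Using the case $k=1$ of the last display, we conclude that
\[
\artanh e^{-2J_k(a,b)}\le g\big(\artanh e^{-2J(a,b)}\big)=\artanh e^{-2kJ(a,b)}.\qedhere
\]
\end{proof}

\end{document}
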